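\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\renewcommand{\theenumi}{\roman{enumi}}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\O{\mathcal O}
\def\L{\mathcal L}
\def\B{\mathcal B}
\def\H{\mathcal H}
\def\g{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title[Differential operators on rings of invariants]{Marginal weights and the simplicity of rings of differential operators on invariants of reductive groups}
\author{Claude}
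\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a reductive group $G$ act on a smooth affine complex variety $X$, and let $R$ be the ring of invariant functions. A conjecture going back to Levasseur and Stafford predicts that the ring $D(R)$ of differential operators is simple. We attach a Verma bimodule to each nonzero $f\in R$. A proper ideal containing $f$ forces this bimodule to have the marginal weight $0$. Under an inequality between the tangent weights of $X$ and the roots of $G$, we prove that every marginal weight is negative. This settles the conjecture for all representations of $SL_2$, for all irreducible representations of simple groups, for all representations of a simple group $G$ with $\dim V/V^G\geq 2\dim G$, and for the invariants of any number of matrices of any size. Under the same inequality we also prove Bernstein's inequality for $D(R)$.
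\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The following conventions are in force. The ground field is $\C$, and $\N=\{0,1,2,\ldots\}$. Varieties are irreducible, and representations are rational and finite-dimensional. A connected group is called simple if its Lie algebra is simple. Let $G$ be a reductive group with Lie algebra $\g$, acting on a smooth affine variety $X$. Put
$$
S=\C[X],\qquad R=S^G,\qquad \D=D(S),
$$
where $D(\cdot)$ is Grothendieck's ring of differential operators. Restriction to $R$ gives a homomorphism $\D^G\to D(R)$, whose image is denoted by $A$. Thus $R\subseteq A\subseteq D(R)$.

The ring of differential operators on a smooth affine variety is simple. On a singular variety this can fail, as it does for the cubic cone \cite{BGG}. Quotients by reductive groups are expected to behave like smooth varieties.

\begin{conj}[see \cite{LS,Schwarz,VdB96}]\label{conj}
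The ring $D(R)$ is simple.
\end{conj}

The conjecture is known for finite groups and for tori and their finite extensions (see \cite{Musson,VdB91,VdB96}). Levasseur and Stafford \cite{LS} proved it for the classical rings of invariants, by identifying $D(R)$ with a factor of an enveloping algebra. Van den Bergh \cite{VdB96} proved it for certain representations of $SL_2$. Smith and Van den Bergh \cite{SVdB} proved its analogue for linearly reductive groups in positive characteristic, where the connected groups are tori. To our knowledge it has remained open for general representations of every connected nonabelian reductive group.

Let $\lambda:\C^\times\to G$ be a cocharacter. If $\C^\times$ acts through $\lambda$ on a finite-dimensional space $U$, let $\nu_\lambda(U)$ be the sum of the positive weights of $U$, counted with multiplicity.

\begin{defn}\label{defn:heavy}
The $G$-variety $X$ is {\it heavy} if
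$$
\nu_\lambda(T_xX)>\nu_\lambda(\g)
$$
for every nontrivial cocharacter $\lambda$ and every point $x\in X$ fixed by $\lambda$.
\end{defn}

For a representation $V$ the condition reads $\nu_\lambda(V)>\nu_\lambda(\g)$ for all nontrivial $\lambda$. Comparisons of this kind are familiar from harmonic analysis \cite{BK}, gauge theory \cite{GW} and noncommutative resolutions \cite{SpV}. Our main result is the following.

\begin{thm}\label{thm:simple}
If $X$ is heavy then $D(R)$ is simple. If in addition $G$ is connected then $A$ is simple.
\end{thm}

No assumption is made on the stabilizers, on the moment map, or on the surjectivity of $\D^G\to D(R)$. Most representations are heavy. In several natural families the exceptions can be handled directly, and we obtain the conjecture for the whole family.

\begin{thm}\label{thm:cases}
Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}
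\item $G=SL_2$ and $X$ is any representation.
\item $G$ is connected reductive, and $X=\g^m$ or $X=G^m$ with $m\geq 2$, under simultaneous conjugation.
\item $X$ is the space of representations of a symmetric quiver with any dimension vector, and $G$ is the group of base changes.
\item $G$ is connected semisimple and $X=V$ is a representation such that $\dim V/V^H\geq 2\dim G$ for every simple normal subgroup $H$ of $G$.
\item $G$ is simple and $X$ is any irreducible representation.
\end{enumerate}
\end{thm}

A quiver is symmetric if there are as many arrows $i\to j$ as arrows $j\to i$ for all vertices $i,j$. Case (ii) contains the rings of matrix invariants and the character varieties of free groups. By (iv), a simple group has at most finitely many representations with $V^G=0$ for which the conjecture is left undecided. We do not prove the conjecture in full generality.

The proof has a loose parallel in Huang's work \cite{Huang} on the universal Askey--Wilson algebra. There an irreducible module that is too small has a marginal weight, a place at which the ladder of weights stops. A universal property then exhibits the module as a quotient of a Verma module, whose parameters are roots of explicit polynomials. We adapt the terminology of \cite{Huang}. The small object is now a proper factor ring of $A$, and the ladder consists of the powers of an invariant function.

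For $0\neq f\in R$ we consider the {\it Verma bimodule} $M_f=A[s]f^sA$. A scalar $\kappa$ is a {\it marginal weight} of $f$ if $M_f$ does not vanish modulo $A[s]f^{s+1}A$ and $s-\kappa$. Precise definitions are given in Section \ref{s:verma}. A proper ideal containing $f$ produces the marginal weight $0$, so the heart of the matter is the next result.

\begin{thm}\label{thm:marginal}
Suppose that $G$ is connected and $X$ is heavy. For each nonzero $f\in R$ there is a nonzero polynomial $B(s)$, all of whose roots are negative rational numbers, such that
\begin{equation}\label{e:functional}
B(s)f^s\in A[s]f^{s+1}A.
\end{equation}
In particular every marginal weight of $f$ is a negative rational number.
\end{thm}

Two-sided equations of the form \eqref{e:functional} were introduced by Jeffries and Lieberman \cite{JL} under the name of sandwich Bernstein--Sato equations. To produce them we adapt the direct image argument of Kashiwara \cite{Kashiwara} (see also \cite{Lichtin}). A compactification of the action map takes the place of a resolution of singularities. The new ingredient is that heaviness makes the Haar form regular on this compactification.

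Equation \eqref{e:functional} also gives Bernstein's inequality. For invariants of finite groups this inequality was obtained in \cite{AHJNTW}, and for Segre products in \cite{JL}.

\begin{thm}\label{thm:bernstein}
Suppose that $G$ is connected and $X$ is heavy. Then every nonzero module over $A$, and hence every nonzero module over $D(R)$, has Gelfand--Kirillov dimension at least $\dim R$.
\end{thm}

The paper is arranged in this way. Section \ref{s:verma} introduces the Verma bimodules and their universal property. Section \ref{s:haar} treats the Haar form. Theorems \ref{thm:marginal}, \ref{thm:simple}, \ref{thm:cases} and \ref{thm:bernstein} are proved in Sections \ref{s:marginal}, \ref{s:simple}, \ref{s:cases} and \ref{s:bernstein}, respectively. Appendix \ref{s:table} contains a table used for Theorem \ref{thm:cases}(v).

\section{The Verma bimodules and their marginal weights}\label{s:verma}

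Fix a nonzero $f\in R$ and an indeterminate $s$. Let
$$
E=S_f[s]f^s,
$$
with its usual structure of a left $\D[s]$-module. The group $G$ acts on $E$ through $S_f$, and $E^G=R_f[s]f^s$. Define a bijection $t:E\to E$ by $t(p(s)f^s)=p(s+1)f\cdot f^s$. It commutes with $\D$ and $G$, and $ts=(s+1)t$. For $k\in\Z$ the evaluation $s\mapsto k$ is a $\D$-linear map $E\to S_f$.

An element of $\D^G$ that kills $R$ also kills $E^G$, as one sees by evaluating at all large $k$. Hence $A$ acts on $E^G$, and $\Hom_\C(R,E^G)$ is an $A$-bimodule. On this bimodule $s$ and $t$ act by composition on the left. For $i\in\Z$ the symbol $f^{s+i}$ also denotes the map $p\mapsto pf^{s+i}$, defined on $R$ or on $S$.

\begin{defn}\label{defn:verma}
The {\it Verma bimodule} of $f$ is
$$
M_f=A[s]f^sA\subseteq \Hom_\C(R,E^G).
$$
Note that $t^iM_f=A[s]f^{s+i}A$ for all $i\in\Z$, so $tM_f\subseteq M_f$. For $\kappa\in\C$ put
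$$
V_\kappa(f)=M_f/\bigl(tM_f+(s-\kappa)M_f\bigr).
$$
We call $\kappa$ a {\it marginal weight} of $f$ if $V_\kappa(f)\neq0$.
\end{defn}

The next lemma is the universal property that we need.

\begin{lem}\label{lem:universal}
For each $k\in\N$ there is a surjective bimodule homomorphism
$$
V_k(f)\to Af^kA/Af^{k+1}A.
$$
In particular, if $f$ lies in a proper ideal of $A$ then $0$ is a marginal weight of $f$.
\end{lem}
\begin{proof}
Evaluation at $k$ maps $M_f$ onto $Af^kA$, maps $tM_f$ onto $Af^{k+1}A$, and kills $(s-k)M_f$. For the second assertion take $k=0$.
\end{proof}

\begin{lem}\label{lem:root}
If $B(s)\in\C[s]$ satisfies \eqref{e:functional}, then every marginal weight of $f$ is a root of $B(s)$.
\end{lem}
\begin{proof}
The bimodule $V_\kappa(f)$ is generated by the class of $f^s$, and this class is killed by $B(\kappa)$.
\end{proof}

\section{The extension of the Haar form}\label{s:haar}

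In Sections \ref{s:haar} and \ref{s:marginal} the group $G$ is connected and $X$ is heavy. Put
$$
Y=G\times X,\qquad a:Y\to X\times X,\quad a(g,x)=(x,gx).
$$
Choose a locally closed embedding of $G$ in a projective space $\mathbb P$. Embed $Y$ in $\mathbb P\times X\times X$ by $(g,x)\mapsto(g,x,gx)$, take the closure, and resolve its singularities without changing $Y$. This gives a smooth variety $\bar Y$ containing $Y$ as an open subset, together with a projective morphism $\phi:\bar Y\to X\times X$ extending $a$.

Let $dg$ be a nonzero invariant form of top degree on $G$, and let $\Omega=\Gamma(X,\omega_X)$.

\begin{prop}\label{prop:haar}
For every $\eta\in\Omega$, the form $dg\wedge\eta$ on $Y$ extends to a regular form on $\bar Y$.
\end{prop}
\begin{proof}
It is enough to check regularity along a prime divisor $Z\subseteq\bar Y\setminus Y$. Choose \'etale coordinates $z,y_2,\ldots,y_n$ near the generic point of $Z$, with $Z=\{z=0\}$. The completed local ring is $\C(Z)[[z]]$, where the coefficient field contains the $y_j$. Let $F$ be an algebraic closure of $\C(Z)$, and put $O=F[[z]]$ and $K=F((z))$. The vector fields
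$$
\partial_1=z\,\partial/\partial z,\qquad \partial_j=\partial/\partial y_j\quad(2\leq j\leq n)
$$
extend to derivations of $K$ that preserve every $z^mO$. We must show that
\begin{equation}\label{e:goal}
\ord_z\,(dg\wedge\eta)(\partial_1,\ldots,\partial_n)\geq 1.
\end{equation}

{\it Step 1: the cocharacter.} The map $\operatorname{Spec}O\to\bar Y$ gives a point $(g,x)\in Y(K)$ such that $x$ and $gx$ lie in $X(O)$. We have $g\notin G(O)$. Otherwise, since $\bar Y$ is separated, the generic point of $Z$ would lie in $Y$. By the Cartan decomposition \cite{IM},
$$
g=k_1\lambda(z)k_2
$$
with $k_1,k_2\in G(O)$ and a nontrivial cocharacter $\lambda$ defined over $\C$. Put $x'=k_2x$. Then both $x'$ and $\lambda(z)x'=k_1^{-1}gx$ lie in $X(O)$.

Say that $p\in S$ has weight $w$ if $p(\lambda(c)v)=c^wp(v)$ for all $c\in\C^\times$ and $v\in X$. For such $p$, both $p(x')$ and $z^wp(x')$ lie in $O$. Hence
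\begin{equation}\label{e:order}
\ord_z p(x')\geq\max(-w,0).
\end{equation}

{\it Step 2: coordinates on $X$.} By \eqref{e:order}, all functions of negative weight vanish at the closed point $x'(0)\in X(F)$. So the limit $x_0=\lim_{c\to0}\lambda(c)x'(0)$ exists, and it is fixed by $\lambda$. Choose $p_1,\ldots,p_r\in S$, of weights $w_1,\ldots,w_r$, whose differentials form a basis of the cotangent space at $x_0$. The open set $U\subseteq X$ on which these differentials form a basis is $\lambda$-stable and contains $x_0$. It therefore contains $x'(0)$, so $x'\in U(O)$.

The fixed locus of $\lambda$ in $U$ is nonempty, so it has a complex point. The tangent weights at this point are $w_1,\ldots,w_r$. Heaviness, applied to $\lambda^{-1}$, gives
\begin{equation}\label{e:heavy}
\sum_{i=1}^r\max(-w_i,0)\geq\nu_{\lambda^{-1}}(\g)+1=\nu_\lambda(\g)+1.
\end{equation}

{\it Step 3: the determinant.} The value in \eqref{e:goal} is an $O$-multiple of the determinant whose $j$th column is $(g^{-1}\partial_jg,\ \partial_jx)$. Here and below, columns are written in $O$-bases of $\g(O)$ and of the tangent space at the relevant $O$-point. Put
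$$
\zeta_j=k_1^{-1}\partial_jk_1\in\g(O),\qquad \xi_j=(\partial_jk_2)k_2^{-1}\in\g(O).
$$
Applying $\Ad(k_2)$ to the first block of rows and the differential of $k_2$ to the second block changes the determinant by a unit. The $j$th column becomes
$$
(\theta_j,\ \partial_jx'-\xi_j\cdot x'),\qquad
\theta_j=\Ad(\lambda(z)^{-1})\zeta_j+\frac{\partial_jz}{z}\,\dot\lambda+\xi_j.
$$
Here $\dot\lambda\in\g$ is the derivative of $\lambda$ at $1$, and $\xi\cdot x'$ is the value at $x'$ of the vector field induced by $\xi$.

Write $\g=\bigoplus_m\g_m$, where $\Ad\lambda(c)=c^m$ on $\g_m$, and denote components by a second subscript. Then $\theta_{j,0}\in\g_0(O)$, and $\theta_{j,m}=z^{-m}\zeta_{j,m}+\xi_{j,m}$ for $m\neq0$. So every row belonging to $\g_m$ has order at least $-\max(m,0)$. In total the first block contributes at least $-\nu_\lambda(\g)$ to the order of the determinant.

Next add $\sum_{m<0}\theta_{j,m}\cdot x'$ to the second block of the $j$th column, for every $j$. This is a row operation over $K$, so the determinant is unchanged. The second block becomes
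\begin{equation}\label{e:block}
\partial_jx'-\sum_{m\geq0}\xi_{j,m}\cdot x'+\sum_{m<0}z^{-m}\zeta_{j,m}\cdot x'.
\end{equation}
We evaluate $dp_i$ on \eqref{e:block}. The first term gives $\partial_j(p_i(x'))$, which has order at least $\max(-w_i,0)$ by \eqref{e:order}. For $\xi\in\g_m$, the function $v\mapsto dp_i(\xi\cdot v)$ has weight $w_i-m$. Its value at $x'$ therefore has order at least $\max(m-w_i,0)$. If $m\geq0$, this is at least $\max(-w_i,0)$. If $m<0$, the extra factor $z^{-m}$ gives order at least
$$
-m+\max(m-w_i,0)=\max(-w_i,-m)\geq\max(-w_i,0).
$$
Thus the whole row belonging to $dp_i$ has order at least $\max(-w_i,0)$.

The determinant consequently has order at least $\sum_i\max(-w_i,0)-\nu_\lambda(\g)$. Now \eqref{e:goal} follows from \eqref{e:heavy}.
\end{proof}

\section{Proof for Theorem \ref{thm:marginal}}\label{s:marginal}

Fix a nonzero $f\in R$. We use two standard results on $D$-modules.

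The first is Kashiwara's theorem \cite{Kashiwara}. If $h$ is a nonzero regular function on a smooth variety $W$, then there is a nonzero polynomial $b(s)$, all of whose roots are negative rational numbers, such that $b(s)h^s$ is a section of the sheaf $\D_W[s]h^{s+1}$.

The second is that direct image under a projective morphism preserves coherence \cite[Theorem 2.5.1]{HTT}. We use it for $\D_W[s]$-modules. The proof is the same in the presence of the central variable $s$: one resolves by modules induced from coherent $\O_W$-modules.

Let $\int_G:\C[G]\to\C$ be the invariant functional with $\int_G1=1$. For $\psi\in\C[G]$ define $I_\psi:S\to S$ by
$$
(I_\psi p)(x)=\int_G\psi(g)\,p(gx).
$$
Then $I_1$ is the Reynolds operator of $S$. The Reynolds operator of $E$ is also written $I_1$, and that of $\D[s]$ is written $P\mapsto P^\natural$. The space $\Hom_\C(S,E)$ is a $\D$-bimodule on which $s$ and $t$ act.

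\begin{lem}\label{lem:lattice}
There is a subspace $\B\subseteq\Hom_\C(S,E)$, stable under $s$ and $t$, with the following properties.
\begin{enumerate}
\item $f^sI_1\in\B$.
\item $b(s)\B\subseteq t\B$ for a nonzero polynomial $b(s)$ whose roots are negative rational numbers.
\item $\B\subseteq\sum_{\psi\in\Psi}\D[s]f^{s-m}I_\psi\D$ for some $m\in\N$ and some finite set $\Psi\subseteq\C[G]$.
\end{enumerate}
\end{lem}
\begin{proof}
Regard $f$ as a function on $\bar Y$ through the first component of $\phi$. Consider the coherent right $\D_{\bar Y}[s]$-module
$$
\L=\omega_{\bar Y}\otimes_{\O_{\bar Y}}\D_{\bar Y}[s]f^s.
$$
The shift $t$ is an injective $\D_{\bar Y}$-linear endomorphism of $\L$. By Kashiwara's theorem $b(s)\L\subseteq t\L$, with $b(s)$ as in (ii). Hence $b(s)=t\circ b'$ for a $\D_{\bar Y}$-linear endomorphism $b'$ of $\L$. Let
$$
\H=\mathbb H^0\bigl(\bar Y,\ \L\otimes^{\mathbb L}_{\D_{\bar Y}}\D_{\bar Y\to X\times X}\bigr).
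$$
Since $X\times X$ is affine, $\H$ is the module of global sections of the zeroth direct image of $\L$. So $\H$ is a finitely generated right $(\D\otimes\D)[s]$-module. By functoriality $s$ and $t$ act on $\H$, and $b(s)\H\subseteq t\H$. Every global section $\sigma$ of $\L$ has a class $\sigma\otimes1$ in $\H$.

Restriction to the affine open set $Y_f=G\times X_f$ gives a map from $\H$ to
$$
\H'=\Gamma(Y_f,\L)\otimes_{D(\C[Y_f])}\bigl(\C[Y_f]\otimes_{S\otimes S}(\D\otimes\D)\bigr).
$$
It commutes with $\D\otimes\D$, $s$ and $t$. Since $f$ is invertible on $Y_f$, we have $\Gamma(Y_f,\L)=\C[G]\,dg\otimes(\Omega\otimes_SE)$. Applying $\int_G$ to the first factor gives a map
$$
\textstyle\int:\Gamma(Y_f,\L)\to\Omega\otimes_SE.
$$
This map commutes with the right action of $\D$ along $X$. It kills $\sigma\cdot\xi$ for every left invariant vector field $\xi$ on $G$.

For $p\in S$ let $\tilde p\in\C[Y]$ be the function $(g,x)\mapsto p(gx)$. We claim that the formula
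$$
\Phi\bigl(\sigma\otimes(P\otimes Q)\bigr)(p)=\Bigl(\int\sigma\,\widetilde{Qp}\Bigr)\cdot P
$$
defines a map $\Phi:\H'\to\Hom_\C(S,\Omega\otimes_SE)$. The formula is clearly compatible with functions. For a vector field $\xi$ on $Y_f$ and $u=\widetilde{Qp}$ we have
\begin{equation}\label{e:parts}
\int(\sigma\cdot\xi)\,u=\int(\sigma u)\cdot\xi+\int\sigma\,\xi(u).
\end{equation}
By the chain rule, the last term of \eqref{e:parts} is the contribution of the second component of $da(\xi)$. If $\xi$ is a left invariant field on $G$, then the first component of $da(\xi)$ is zero, and so is the first term on the right. If $\xi$ is a vector field on $X$, then the first component of $da(\xi)$ is $\xi$, and the first term on the right is $(\int\sigma u)\cdot\xi$. These two kinds of fields generate all vector fields on $Y_f$ over $\C[Y_f]$, so the claim follows.

The map $\Phi$ commutes with $s$ and $t$. It is right $\D\otimes\D$-linear, where the first copy of $\D$ acts on the values of a map and the second acts by composition on the right.

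As $\Omega$ is an invertible $S$-module, $\Hom_\C(S,\Omega\otimes_SE)=\Omega\otimes_S\Hom_\C(S,E)$. Tensoring with $\Omega$ is the usual equivalence between left and right $\D$-modules. So the image of $\H$ is $\Omega\otimes_S\B$ for a $\D$-subbimodule $\B\subseteq\Hom_\C(S,E)$. This subbimodule is stable under $s$ and $t$, satisfies (ii), and is finitely generated over $\D[s]\otimes\D^{\rm op}$.

For $\psi\in\C[G]$, $\eta\in\Omega$ and $i\in\N$ we have
\begin{equation}\label{e:kernel}
\Phi\bigl(\psi\,dg\wedge\eta\,f^{s-i}\otimes1\bigr)=\eta\otimes f^{s-i}I_\psi.
\end{equation}
The elements to which $\Phi$ is applied here generate $\H'$ over $(\D\otimes\D)[s]$. Since $\B$ is finitely generated, (iii) follows.

Finally, Proposition \ref{prop:haar} shows that $dg\wedge\eta\,f^s$ is a global section of $\L$ for every $\eta\in\Omega$. By \eqref{e:kernel}, $\eta\otimes f^sI_1\in\Omega\otimes_S\B$ for every $\eta$. This gives (i).
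\end{proof}

Define $\pi:\Hom_\C(S,E)\to\Hom_\C(R,E^G)$ by $\pi(u)=I_1\circ u|_R$. This map commutes with $s$ and $t$.

\begin{lem}\label{lem:bounded}
For all $\psi\in\C[G]$ and $m\in\N$ there is $N\in\N$ such that
$$
\pi\bigl(\D[s]f^{s-m}I_\psi\D\bigr)\subseteq t^{-N}M_f.
$$
\end{lem}
\begin{proof}
For $Q\in\D$ and $p\in R$ we have $I_\psi Qp=Q_\psi p$, where $Q_\psi=\int_G\psi(g)\,(g^{-1}\cdot Q)\in\D$. By Schur orthogonality, $Q_\psi$ lies in a finite sum $\D'$ of isotypic components of $\D$ that depends only on $\psi$. Each isotypic component of $\operatorname{gr}\D=\C[T^*X]$ is a finite module over $\C[T^*X]^G$. Hence $\D'=\sum_lQ_l\D^G$ for finitely many operators $Q_l$.

Let $r$ bound the orders of the $Q_l$, and put $N=m+r$. Then
$$
f^{s-m}Q_l=Q_l(s)f^{s-N},\qquad
Q_l(s)=\sum_{k=0}^r\binom{s-m}{k}(\ad f)^k(Q_l)\,f^{r-k}\in\D[s].
$$
Now let $P\in\D[s]$ and $Q\in\D$, and write $Q_\psi=\sum_lQ_lQ_l'$ with $Q_l'\in\D^G$. We obtain
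$$
\pi(Pf^{s-m}I_\psi Q)=\sum_l(PQ_l(s))^\natural\,f^{s-N}\,Q_l'|_R,
$$
which lies in $A[s]f^{s-N}A=t^{-N}M_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marginal}]
Let $L=\pi(\B)$. By Lemmas \ref{lem:lattice} and \ref{lem:bounded} there is $N\in\N$ such that
$$
f^s\in L,\qquad b(s)L\subseteq tL,\qquad L\subseteq t^{-N}M_f.
$$
For each $k\in\N$ we have $b(s+k)\,t^kL=t^kb(s)L\subseteq t^{k+1}L$. Put
$$
B(s)=b(s)\,b(s+1)\cdots b(s+N).
$$
Then $B(s)f^s\in t^{N+1}L\subseteq tM_f$, which is \eqref{e:functional}. All roots of $B(s)$ are negative rational numbers. The last assertion follows from Lemma \ref{lem:root}.
\end{proof}

\section{Proof for Theorem \ref{thm:simple}}\label{s:simple}

\begin{lem}\label{lem:meet}
Let $A'$ be a ring with $R\subseteq A'\subseteq D(R)$. Every nonzero ideal of $A'$ contains a nonzero element of $R$. Consequently, if $A'$ is simple then so is $D(R)$.
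\end{lem}
\begin{proof}
Take a nonzero element of least order in the ideal. Its commutators with elements of $R$ lie in the ideal and have smaller order, so they vanish. The element therefore lies in $R$. In particular, a nonzero ideal of $D(R)$ meets $A'$ in a nonzero ideal, and this gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
First let $G$ be connected. Suppose that $A$ has a nonzero proper ideal. By Lemma \ref{lem:meet} it contains a nonzero $f\in R$. By Lemma \ref{lem:universal}, $0$ is a marginal weight of $f$. This contradicts Theorem \ref{thm:marginal}. Hence $A$ is simple, and so is $D(R)$ by Lemma \ref{lem:meet}.

In general, let $G^\circ$ be the identity component of $G$ and let $R^\circ=S^{G^\circ}$. Heaviness depends only on $G^\circ$, so $D(R^\circ)$ is simple. Let $\Gamma$ be the finite image of $G$ in the automorphism group of $R^\circ$.

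The ring $D(R^\circ)$ embeds in the ring of differential operators on the fraction field of $R^\circ$, where orders add under multiplication. So its units have order zero and commute with $R^\circ$. It follows that no nontrivial element of $\Gamma$ acts on $D(R^\circ)$ by an inner automorphism. In characteristic zero, the fixed ring of a finite group of outer automorphisms of a simple ring is simple \cite[Corollary 2.6]{Montgomery}. Thus $D(R^\circ)^\Gamma$ is simple. Its image in $D(R)$ is a simple ring containing $R$, and Lemma \ref{lem:meet} applies.
\end{proof}

\section{Proof for Theorem \ref{thm:cases}}\label{s:cases}

If $R$ is a polynomial ring then $D(R)$ is a Weyl algebra, which is simple. In all other cases we verify heaviness.

\begin{proof}[Proof of Theorem \ref{thm:cases}(i), (ii)]
(i): Let $X=\bigoplus_iS^{d_i}\C^2$ and let $\lambda$ be the coroot. Then
$$
\nu_\lambda(X)=\sum_i\lfloor(d_i+1)^2/4\rfloor,\qquad \nu_\lambda(\g)=2.
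$$
So $X$ is heavy unless its nontrivial part is $0$, $\C^2$, $\C^2\oplus\C^2$ or $S^2\C^2$. In these four cases $R$ is a polynomial ring.

(ii): The action factors through the adjoint group of $G$. For a nontrivial cocharacter $\lambda$ of that group, $\nu_\lambda(\g)>0$. At a point $x$ fixed by $\lambda$ we have $T_xX\cong\g^m$, so $\nu_\lambda(T_xX)=m\,\nu_\lambda(\g)>\nu_\lambda(\g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cases}(iii)]
Let $(n_i)$ be the dimension vector. We may assume that all $n_i$ are positive. Put $e_i=\sum_{i\to j}n_j-n_i$, the sum being over the arrows leaving $i$.

We first use a reduction step of Bocklandt \cite{Bocklandt}. Suppose that the vertex $v$ has no loop and $e_v\leq0$. By the fundamental theorems for $GL_{n_v}$, the ring $R$ is unchanged if we delete $v$ and insert an arrow $i\to j$ for every path $i\to v\to j$. The new quiver is again symmetric. Repeating this, we may assume that there is no such vertex.

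A connected component consisting of one vertex with one loop has a polynomial ring of invariants. We replace it by an affine space with the trivial group. Every remaining vertex now has $e_i>0$. Finally we divide $G$ by the scalars on each component, which act trivially.

After passing to a multiple, a cocharacter $\lambda$ is given by integer gradings of the spaces $\C^{n_i}$. For $k\in\Z$, let $x_i^{(k)}n_i$ be the dimension of the part of $\C^{n_i}$ of degree greater than $k$. Since $\max(u-v,0)=\#\{k\mid v\leq k<u\}$, we have $\nu_\lambda(X)-\nu_\lambda(\g)=\sum_kq(x^{(k)})$, where
\begin{align*}
q(x)&=\sum_{i\to j}n_in_j(1-x_i)x_j-\sum_in_i^2x_i(1-x_i)\\
&=\sum_ie_in_ix_i(1-x_i)+\frac12\sum_{i\to j}n_in_j(x_i-x_j)^2.
\end{align*}
The second equality uses the symmetry of the quiver. So $q(x^{(k)})\geq0$, with equality only if $x^{(k)}$ is identically $0$ or identically $1$ on each component. If equality holds for all $k$, then $\lambda$ is trivial. Hence $X$ is heavy.
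\end{proof}

For the rest of this section $G$ is connected and semisimple. Fix a maximal torus, positive roots with half sum $\rho$, and an inner product invariant under the Weyl group. For a representation $V$ put
$$
\|\lambda\|_V=\sum_w|w(\lambda)|,
$$
the sum being over the weights of $V$ with multiplicity. These weights add up to zero, so $\|\lambda\|_V=2\nu_\lambda(V)$. For dominant $\lambda$ we have $\|\lambda\|_\g=4\rho(\lambda)$.

\begin{lem}\label{lem:average}
Let $G$ be simple, and let $V$ be irreducible with highest weight $\mu\neq0$. Then $\|\lambda\|_V\geq c(V)\|\lambda\|_\g$ for all $\lambda$, where
$$
c(V)=\frac{\dim V}{2\dim\g}\left(1+\frac{(\mu,\mu)}{(\mu,2\rho)}\right)>\frac{\dim V}{2\dim\g}.
$$
\end{lem}
\begin{proof}
The trace form of $V$ is a multiple $\ell$ of the chosen inner product. Taking the trace of the Casimir element gives $\ell\dim\g=(\mu,\mu+2\rho)\dim V$. For every root $\alpha$ we thus have $\ell\alpha=\sum_w(w,\alpha)w$. Evaluate at $\lambda$, take absolute values and sum over all roots:
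$$
\ell\,\|\lambda\|_\g\leq\sum_w|w(\lambda)|\sum_\alpha|(w,\alpha)|.
$$
The inner sum equals $2(w^+,2\rho)$, where $w^+$ is the dominant conjugate of $w$. It is at most $2(\mu,2\rho)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cases}(iv)]
Write $\lambda=\sum_H\lambda_H$ according to the simple factors $H$ of $G$. The function $\|\cdot\|_V$ is convex and invariant under the Weyl group. Averaging over the Weyl groups of the other factors gives $\|\lambda\|_V\geq\|\lambda_H\|_V$. Apply Lemma \ref{lem:average} to the nontrivial irreducible $H$-summands of $V$. If $\lambda_H\neq0$, we get
$$
\|\lambda\|_V>\frac{\dim V/V^H}{2\dim H}\,\|\lambda_H\|_\g\geq\frac{\dim G}{\dim H}\,\|\lambda_H\|_\g.
$$
Therefore, for $\lambda\neq0$,
$$
\|\lambda\|_\g=\sum_H\|\lambda_H\|_\g<\sum_H\frac{\dim H}{\dim G}\,\|\lambda\|_V=\|\lambda\|_V.
$$
So $V$ is heavy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cases}(v)]
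Let $X=V$ be irreducible. If $\dim V\leq\dim\g$, then $R$ is a polynomial ring by the classification of Kac, Popov and Vinberg \cite{KPV}. If $\dim V\geq2\dim\g$, then (iv) applies. By Weyl's dimension formula, the remaining pairs $(\g,\mu)$ are those in (a)--(c) below, up to isomorphism. Fundamental weights are numbered as in Bourbaki.

(a) $(\mathfrak{so}_n,2\varpi_1)$ for $n\geq5$, $(A_7,\varpi_4)$, $(A_8,\varpi_3)$, $(C_4,\varpi_4)$ and $(D_8,\varpi_8)$. In these cases $R$ is again a polynomial ring by \cite{KPV}.

(b) $(A_{n-1},3\varpi_1)$ for $2\leq n\leq8$, where
$$
c(V)=\frac{(n+2)(n+3)}{12(n-1)}>1,
$$
together with the following pairs.
$$
\begin{array}{c|cccccccc}
\g&A_1&A_2&A_2&A_4&A_4&B_2&B_3&G_2\\
\mu&4\varpi_1&4\varpi_1&2\varpi_1+\varpi_2&\varpi_1+\varpi_2&\varpi_1+\varpi_3&\varpi_1+\varpi_2&2\varpi_3&2\varpi_1\\
c(V)&5/2&35/16&5/3&11/10&6/5&6/5&10/9&27/20
\end{array}
$$
All of these are heavy by Lemma \ref{lem:average}.

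(c) $(A_3,\varpi_1+\varpi_2)$, $(A_8,\varpi_4)$, $(A_n,\varpi_3)$ for $9\leq n\leq13$, $(C_4,\varpi_3)$, $(B_7,\varpi_7)$, $(B_8,\varpi_8)$ and $(D_9,\varpi_9)$. For a real weight $\gamma$ put
\begin{equation}\label{e:xi}
\xi=\sum_w\sgn(w,\gamma)\,w,
\end{equation}
where $\sgn0=0$ and the sum is over the weights of $V$ with multiplicity. Then $\|\lambda\|_V\geq\xi(\lambda)$ for all $\lambda$. In each case Appendix \ref{s:table} exhibits $\gamma$ such that $\xi-4\rho$ is positive on all nonzero dominant $\lambda$. So $V$ is heavy.
\end{proof}

\section{Proof for Theorem \ref{thm:bernstein}}\label{s:bernstein}

We follow the method of Bavula \cite{Bavula}, as developed in \cite{AHJNTW,JL}. The point is to recover $1$ from any nonzero operator at a cost that is linear in its degree.

Let $d=\dim R$, and let $\C[y]=\C[y_1,\ldots,y_d]\subseteq R$ be a Noether normalization. Let $\partial_j=\partial/\partial y_j$, a derivation of the fraction field of $R$. By generic smoothness there is a nonzero $h\in R$ such that $S_h$ is smooth over $R_h$ and all $\partial_j$ preserve $R_h$. Each $\partial_j$ then lifts to a derivation of $S_h$, and the Reynolds operator makes the lift invariant. After replacing $h$ by a power, we have $h\partial_j\in A$ and $\partial_j(h)\in R$.

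By Theorem \ref{thm:marginal} there are $P_l(s)\in A[s]$ and $Q_l\in A$ such that
\begin{equation}\label{e:h}
B(k)h^k=\sum_lP_l(k)h^{k+1}Q_l,\qquad B(k)\neq0\qquad(k\in\N).
\end{equation}
Fix finitely many generators of $R$ that include the $y_j$, and let $R_n$ be the span of the products of at most $n$ of them. The algebra $A$ is finitely generated, since $\operatorname{gr}\D^G=\C[T^*X]^G$ is. Choose a finite-dimensional generating subspace $F_1\subseteq A$ that contains $1$, the generators of $R$, the elements $h\partial_j$ and $\partial_j(h)$, the $Q_l$, and the coefficients of the $P_l(s)$. Put $F_i=F_1^i$.

\begin{lem}\label{lem:linear}
There is a positive integer $C$ such that $1\in F_{Ci}\,\delta\,F_{Ci}$ for all $i\geq1$ and all nonzero $\delta\in F_i$.
\end{lem}
\begin{proof}
Say that $\delta'$ is obtained from $\delta$ at cost $n$ if $\delta'\in F_n\delta F_n$. Costs add. All implied constants below are independent of $i$ and $\delta$.

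By the Leibniz rule there is $c$ such that every element of $F_1$ has order at most $c$ and maps each $R_n$ into $R_{n+c}$. Taking at most $ci$ commutators of $\delta$ with generators of $R$, we obtain a nonzero $p\in R\cap F_{O(i)}$ at cost $O(i)$. Moreover $p=p(1)\in R_{O(i)}$.

On a fixed finite set of $\C[y]$-module generators of $R$, multiplication by $p$ is given by a matrix with entries of degree $O(i)$. The Cayley--Hamilton theorem gives an integral equation for $p$, of bounded degree, with coefficients of degree $O(i)$. After a power of $p$ is cancelled, its constant term $u\in\C[y]$ is nonzero and lies in $pR_{O(i)}$. So $u$ is obtained at cost $O(i)$, and $\deg u=O(i)$.

For all $v\in\C[y]$ and $k\in\N$,
$$
[h\partial_j,h^kv]-k\,\partial_j(h)\,h^kv=h^{k+1}\partial_j(v).
$$
Each use of this identity costs $1$. Differentiating $u$ down to a nonzero constant, we obtain $h^k$ with $k=O(i)$ at cost $O(i)$. Finally, $k$ applications of \eqref{e:h} lead from $h^k$ to $1$ at cost $k$.
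\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernstein}]
Let $v$ be a nonzero element of a left $A$-module. If a nonzero $\delta\in F_i$ killed $F_{Ci}v$, then Lemma \ref{lem:linear} would give $v=0$. Hence $F_i$ embeds in $\Hom_\C(F_{Ci}v,F_{(C+1)i}v)$, and so
$$
\dim F_i\leq(\dim F_{(C+1)i}v)^2.
$$
The operators $y_1^{a_1}\cdots y_d^{a_d}(h\partial_1)^{b_1}\cdots(h\partial_d)^{b_d}$ are linearly independent, as their principal symbols show. Thus $\dim F_i\geq\binom{i+2d}{2d}$, and $Av$ has Gelfand--Kirillov dimension at least $d$. Right modules are treated in the same way. For a $D(R)$-module, restrict to $A$.
\end{proof}

One question is left open.

\begin{prob}
Prove Conjecture \ref{conj} for the remaining actions that are not heavy, starting with the finitely many undecided representations with $V^G=0$ of each simple group. For such actions $A$ need not be simple, so operators that do not lift to $X$ may be required.
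\end{prob}

\appendix

\section{The weights $\xi$ for Theorem \ref{thm:cases}(v)}\label{s:table}

The table gives the weight \eqref{e:xi} in the standard orthonormal coordinates. Each entry is a signed count over the weights of $V$. We take $\gamma=\rho$, except in the last two rows, where $\gamma$ is the weight $\rho$ of $B_7$ followed by zeros. In type $A$ both vectors change sign when the coordinates are reversed, and only the positive half is displayed.

$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|l|l}
\g&\mu&\xi&4\rho\\ \hline\hline
A_3&\varpi_1+\varpi_2&9,3&6,2\\
A_8&\varpi_4&29,20,13,6&16,12,8,4\\
A_9&\varpi_3&24,18,12,8,4&18,14,10,6,2\\
A_{10}&\varpi_3&30,24,17,12,7&20,16,12,8,4\\
A_{11}&\varpi_3&37,31,23,17,11,5&22,18,14,10,6,2\\
A_{12}&\varpi_3&45,38,30,22,16,9&24,20,16,12,8,4\\
A_{13}&\varpi_3&54,46,38,28,22,14,6&26,22,18,14,10,6,2\\ \hline
C_4&\varpi_3&22,16,10,8&16,12,8,4\\
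B_7&\varpi_7&34,26,22,14,14,6,2&26,22,18,14,10,6,2\\
B_8&\varpi_8&68,52,44,28,28,12,4,0&30,26,22,18,14,10,6,2\\
D_9&\varpi_9&68,52,44,28,28,12,4,0,0&32,28,24,20,16,12,8,4,0
\end{array}
$$

In every row all partial sums of the displayed coordinates of $\xi-4\rho$ are positive, and in type $D_9$ the last coordinate is zero. Hence $\xi-4\rho$ is positive on every fundamental coweight.

\end{document}
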